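# Uniformly bounded multiplicities for $p$-adic symmetric spaces in odd residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of odd residue characteristic, and let $H$ be the fixed group of an involution. We prove that $\dim\operatorname{Hom}_H(\pi,\mathbb C)$ is bounded, for all irreducible $\pi$, by a constant depending only on the absolute rank of $G$. We prove a similar bound for compact groups. This settles the symmetric case of the Aizenbud–Avni conjecture in odd residue characteristic. The proof uses no construction of supercuspidal representations.

## 1. Introduction

Throughout, $F$ is a non-archimedean local field of **odd** residue characteristic $p$. It may have characteristic $0$ or $p$. Representations are smooth and complex. A character is *unramified* if it is trivial on all compact subgroups.

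Aizenbud and Avni conjectured that multiplicities in functions on a spherical variety are bounded uniformly in the representation and in the base ring [AA1], [AA2, Conjecture C]. The base ring is a finite field, a local field, or its ring of integers, with small characteristics excluded in the last two cases. The finite field case is known [AA1], [Sh]. For general symmetric spaces over local fields and rings, the best previous results known to me are these.

* Delorme [Dm] proved finiteness for each individual representation.
* Aizenbud and Avni [AA2] bounded the multiplicities for compact $p$-adic groups with $p$ odd. Their bound depends on the residue degree.
* Dagan [Da] bounded them for reductive $p$-adic groups, assuming that $\operatorname{char}F=0$, that the group splits over a tame extension, and that $p>\operatorname{rank}+1$. This bound also depends on the residue degree.

Dagan's proof uses the exhaustion of supercuspidal representations by Yu's construction. The dependence on the residue degree and the case of small $p$ are left open in [Da, §1.3]. We remove all these restrictions for odd $p$.

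**Theorem A.** *For every $r$ there is a constant $C(r)$ with the following property. Let $\mathbf G$ be a connected reductive $F$-group of absolute rank at most $r$, and let $\theta$ be an $F$-automorphism with $\theta^2=1$. Put $G=\mathbf G(F)$, $H=G^\theta$ and $\mathbf X=\mathbf G/\mathbf G^\theta$. For every irreducible representation $\pi$ of $G$ and every unramified character $\chi$ of $H$,*
$$\dim\operatorname{Hom}_H(\pi,\chi)\le C(r),\qquad \dim\operatorname{Hom}_G\big(\pi,C^\infty(\mathbf X(F))\big)\le C(r).$$

**Theorem B.** *Let $\tilde K\subset \mathrm{GL}_d(F)$ be a compact subgroup and $K$ an open subgroup of index two. Let $\Omega$ be the set of involutions in $\tilde K\smallsetminus K$, and let $K_t$ be the centralizer of $t$ in $K$. For every irreducible representation $\rho$ of $K$,*
$$\sum_{t\in\Omega/K}\dim\rho^{K_t}\le (2d)^d\beta^2,\qquad \beta=d!\,2^{d^2}.$$

If $\theta$ is a continuous involution of a compact group $K\subset\mathrm{GL}_n(F)$, then $K\rtimes\langle\theta\rangle$ embeds in $\mathrm{GL}_{2n}(F)$. So Theorem B covers symmetric spaces over rings of integers.

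Theorem A is false for $p=2$. Take the diagonal torus $H\subset\mathrm{SL}_2(F)$, and let $\pi$ come from an unramified principal series of $\mathrm{PGL}_2(F)$ in general position. The Hecke functionals attached to the quadratic characters give $\dim\operatorname{Hom}_H(\pi,\mathbb C)\ge|F^\times/F^{\times2}|$. This is unbounded over the finite extensions of $\mathbb Q_2$. We make no claim about a fixed dyadic field, or about spherical varieties that are not symmetric.

**Method.** In the setting of Hayashi [Ha], where $2$ is invertible, fixed loci of involutions are smooth, and the fibres of the Springer map split into open and closed orbits, which can be described uniformly in the base. In §7 a pro-$p$ analogue of this principle counts orbits on flag varieties. In §3 we study the map $g\theta\mapsto g\theta(g)$. Over the elements of odd pro-order, this map splits into open and closed pieces indexed by classes of involutions. This converts multiplicities into twisted Frobenius–Schur indicators on centralizers. (For finite groups the underlying count is classical; see [Mu].)

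We then write the resulting class functions as averages of *integral* virtual characters, and use the inequality $\sum|a_i|\le\sum a_i^2$ for integers. This proves Theorem B. Sections 4–6 supply what is needed to run the same argument on the Bruhat–Tits building.

## 2. Conventions

"Bounded" and $\ll$ refer to constants depending only on $r$. We write $G^1$ for the subgroup of $G$ generated by its compact subgroups. There are finitely many root data of rank at most $r$ equipped with a finite group of automorphisms. Hence the following are bounded:

* the order of the absolute Weyl group $W$;
* the index in $G$ of $G^1$ times the split centre;
* the lengths of parabolic inductions $i_P$ and Jacquet modules $r_P$ of irreducible representations;
* the least $d$ for which there is a closed embedding $\mathbf G\rtimes\mathbb Z/2\subset\mathrm{GL}_d$, where the generator of $\mathbb Z/2$, also written $\theta$, acts by $\theta$.

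We fix such an embedding. Subscripts on groups denote centralizers or stabilizers. The probability Haar measure of a compact group $J$ is $e_J$.

An element of $\mathrm{GL}_d(F)$ is *compact* if it lies in a compact subgroup. This is an open and closed condition. Every compact subgroup has an open normal pro-$p$ subgroup. So a compact element is uniquely a commuting product $g=g_2g'$, where $g_2$ is a *$2$-element* (of finite $2$-power order) and $g'$ is *odd* (contained in a compact group of odd pro-order). For fixed $F$ and $d$, the $2$-elements have only finitely many possible orders.

Let $J$ be a compact pro-$p$ subgroup. Counting and Sylow's theorem in finite quotients give two facts.

**(C1)** If a finite $2$-group normalizes $J$ and preserves a coset $gJ$ under conjugation, it fixes a point of $gJ$.

**(C2)** Suppose that a compact element $g$ normalizes $J$. The $2$-part of each element of $gJ$ is $J$-conjugate to $g_2$, and the elements with $2$-part $g_2$ form $gJ_{g_2}$. Hence a locally constant function invariant under $J$-conjugation has the same mean on $gJ$ as on $gJ_{g_2}$.

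In particular, dividing a compact group by an open normal pro-$p$ subgroup is bijective on classes of $2$-elements and surjective on their centralizers.

For a $2$-element $u\in G$, the identity component of its centralizer is reductive and contains $u$. Write $G_u^\circ$ for its $F$-points. The component group is a $2$-group of order at most $|W|$ [SpSt, II.4]. So all odd elements of $G_u$ lie in $G_u^\circ$.

## 3. From multiplicities to indicators

We treat two cases together.

*Compact case.* Put $\Gamma=K$, $\tilde\Gamma=\tilde K$ and $V=\rho$. Let $B$ be a point $\sigma$. Let $U_\sigma$ be an open normal pro-$p$ subgroup of $\tilde K$ acting trivially on $V$.

*Supercuspidal case.* Put $\Gamma=G^1$ and $\tilde\Gamma=G^1\rtimes\langle\theta\rangle$. Let $V$ be an irreducible supercuspidal representation of $G$. Let $B$ be the reduced building. For a facet $\sigma$, let $U_\sigma=U_\sigma^{(e)}$ be the Schneider–Stuhler group of level $e$, and put $U_x=U_\sigma$ for $x\in\sigma$.

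These compact open pro-$p$ groups are permuted by $G\rtimes\langle\theta\rangle$, and they decrease to $1$ as $e\to\infty$. They satisfy ([SS, I.2–I.3], [MS2, §5]):

* **(U1)** $U_\sigma\subset U_\tau$ if $\sigma\subset\bar\tau$.
* **(U2)** $U_z\subset U_xU_y$ if $z\in[x,y]$.

We always take $e$ so large that $U_\tau$ stabilizes every facet sharing a face with $\tau$. Then:

* **(U3)** $U_\tau$ normalizes $U_{\tau'}$ if $\tau,\tau'$ share a face.

In both cases put $\varphi(\sigma,g)=\operatorname{tr}(g\mid V^{U_\sigma})$ for $g\in\Gamma_\sigma$. Let $\Omega$ be the set of involutions in $\tilde\Gamma\smallsetminus\Gamma$.

### Euler integrals

Let $A\subset\tilde\Gamma$ be a finite $2$-group and $Y=B^A$. This is a nonempty closed convex set. Its *cells* are the nonempty sets $\sigma\cap Y$. There are finitely many $\Gamma$-orbits of facets, and finitely many classes of homomorphisms from $A$ to each stabilizer. Hence $\Gamma_A$ has finitely many orbits on the cells of $Y$. Likewise $\tilde\Gamma$ has finitely many classes of $2$-elements.

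Let $\Delta\subset\Gamma_A$ be an open subgroup of finite index. Let $C\subset\tilde\Gamma_A$ be an open and closed set stable under $\Delta$-conjugation. For a $\Delta$-invariant function $\Phi(\sigma,g)$, locally constant in $g$, define
$$I_C(\Delta,Y;\Phi)=\sum_{\sigma\in\Delta\backslash Y}\frac1{\operatorname{vol}\Delta_\sigma}\int_{C\cap\tilde\Gamma_\sigma}(-1)^{\dim(\sigma\cap Y)^g}\,\Phi(\sigma,g)\,dg .$$
The sum is over orbits of facets meeting $Y$, and $dg$ is a Haar measure on $\tilde\Gamma_A$. We omit the subscript when $C=\Delta$. The sign equals $(-1)^{\dim\sigma\cap Y}$ times the orientation character of the cell.

Splitting orbits gives, for open $\Delta'\subset\Delta$ of finite index,
$$I_C(\Delta',Y;\Phi)=[\Delta:\Delta']\,I_C(\Delta,Y;\Phi).\tag{1}$$
If $\Delta=\Gamma_A$ and $C$ is $\Gamma_A$ or $\tilde\Gamma_A\smallsetminus\Gamma_A$, then
$$I_C(\Delta,Y;\Phi)=\sum_s I\big(\Delta_s,Y^s;\ \Phi(\sigma,sy)1_{\rm odd}(y)\big),\tag{2}$$
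where $s$ runs over the $\Delta$-classes of $2$-elements of $C$. To see this, compute each integral in a finite quotient by a pro-$p$ group and sort the elements by their $2$-parts. Then regroup the orbits of pairs $(\sigma,s)$ according to $s$.

For $2$-elements $u,v\in\Gamma$, define
$$\mathsf M=\sum_{t\in\Omega/\Gamma}I(\Gamma_t,B^t;\varphi),\qquad n_v=I\big(\Gamma_v,B^v;|\varphi(\sigma,vy)|^21_{\rm odd}(y)\big),$$
$$\nu_u(\Phi)=I_{\tilde\Gamma_u\smallsetminus\Gamma_u}\big(\Gamma_u,B^u;\Phi(\sigma,x^2)\big).$$

### Frames

A *frame* $E=(E_1,\dots,E_k)$ is the list, in some order, of the eigenspaces in $\bar F^d$ of a $2$-element $u\in\Gamma$. The stabilizer $\Gamma_E$ of all the $E_i$ equals $\Gamma_u$. A compact element $g\in\Gamma_E$ is *regular* if $g_2$ has no common eigenvalue on two different $E_i$.

Let $Z_E$ be the group of $2$-elements of $\Gamma$ that are scalar on every $E_i$. It is a finite abelian group with at most $d$ generators, and it is central in $\tilde\Gamma_u$.

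**Lemma 1.** *$Z_E$ acts trivially on $B^u$.*

*Proof.* In the supercuspidal case, $B^u$ is the enlarged building of a reductive group [PY], so its geodesics extend indefinitely. The distance to $B^{Z_E}$ is a convex $\Gamma_u$-invariant function on $B^u$. It is bounded by cocompactness, hence constant, hence zero. ∎

Thus $B^u$ and $\nu_u$ are the same for all regular $u\in Z_E$. Call them $B^E$ and $\nu_E$.

**Proposition 2.** *There is a finite expansion*
$$\mathsf M=\sum_{E/\Gamma}\sum_j c_{E,j}\,\nu_E\big((b_{E,j}\varphi)(\sigma,w_{E,j}\,g)\big),\qquad \sum_j|c_{E,j}|\le2^d,$$
*where $c_{E,j}$, $w_{E,j}$, $b_{E,j}$ do not depend on $e$, and $w_{E,j}\in Z_E$ is regular. Each $b=b_{E,j}$ has these properties:*

1. *$b(g)$ depends only on the eigenvalues of $g_2$ on each $E_i$;*
2. *$|b|\le\beta$, and $b$ vanishes at non-regular elements;*
3. *$b$ is a virtual character on each compact subgroup of $\Gamma_E$.*

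*Proof. Step 1.* By (2),
$$\mathsf M=\sum_{(t,u)}I\big(\Gamma_{t,u},B^{t,u};\varphi(\sigma,uy)1_{\rm odd}(y)\big).$$
The sum is over classes of commuting pairs, with $t\in\Omega$ and $u$ a $2$-element of $\Gamma$.

Now apply (2) to $\nu_u(\varphi(\sigma,ug)1_{\rm odd}(g))$. An element $x=sy$ has odd square exactly when $s^2=1$. So we obtain the above terms for this $u$, with $uy^2$ in place of $uy$. Squaring is a measure-preserving bijection of the odd elements of a compact group, and $y,y^2$ have the same fixed points. Therefore
$$\mathsf M=\sum_{u/\Gamma}\nu_u\big(\varphi(\sigma,ug)1_{\rm odd}(g)\big)=\sum_{E/\Gamma}\frac1{k!}\sum_{\substack{u\in Z_E\\ \text{regular}}}\nu_E\big(\varphi(\sigma,ug)1_{\rm odd}(g)\big),$$
where $k$ is the length of $E$.

*Step 2.* Fix $E$, put $Z=Z_E$, and let $Z^2$ be its subgroup of squares. Choose a regular element $w$ in each coset of $Z^2$ that contains one. There are at most $2^d$ such cosets.

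For $u=wz^2$, substitute $x\mapsto z^{-1}x$ in $\nu_E$. Lemma 1 permits this. The integrand becomes $\varphi(\sigma,wx^2)$ times the indicator of the condition $(wx^2)_2=u$. Hence the regular $u\in wZ^2$ together contribute
$$\nu_E\big((1_{S_w}\varphi)(\sigma,wg)\big),\qquad S_w=\{g\text{ regular}:g_2\in wZ^2\}.$$

*Step 3.* Let $\mu\subset\bar F^\times$ be a finite cyclic $2$-group containing all eigenvalues of $2$-elements, and identify it with a subgroup of $\mathbb C^\times$. The eigenvalues of $g_2$ on the $E_i$ form a point $x\in\mu^d$, defined up to $W_E=\prod_i\mathfrak S_{\dim E_i}$. The group $Z$ embeds in $\mu^d$, and
$$1_{S_w}(g)=\operatorname*{mean}_{\alpha}\ \alpha(w^{-1}x)\cdot\prod_{(i,l)}\ \operatorname*{mean}_{a\bmod|\mu|}\big(1-(x_i/x_l)^a\big).$$
Here $\alpha$ runs over the characters of $\mu^d$ trivial on $Z^2$, and $i<l$ run over indices in different blocks.

Expand the right side. It is a combination of integral Laurent polynomials $\alpha(x)\prod(1-(x_i/x_l)^{a_{il}})$, with coefficients whose absolute values sum to $1$. Let the functions $b$ be the sums of these polynomials over $W_E$. Averaging over $W_E$ gives the expansion and properties 1 and 2.

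For property 3, note that by (C2) the function $b$ factors through the quotient by any open normal pro-$p$ subgroup. On a nilpotent subgroup of this quotient, $g\mapsto g_2$ is a homomorphism onto the Sylow $2$-subgroup. That subgroup lifts to $\Gamma_E$, and its representations on the $E_i$ have complex counterparts with the same eigenvalues. The function $b$ is an integral polynomial in the characters of their exterior powers and inverse determinants. Brauer's characterization of characters now gives property 3. ∎

Put $N_E=\sum_v n_v$, summed over the $\Gamma_E$-classes of regular $2$-elements $v\in\Gamma_E$. For such $v$ we have $\Gamma_v\subset\Gamma_E$. Also $B^v\subset B^E$, by Lemma 1 applied to $v$. So (2) gives
$$I(\Gamma_E,B^E;|b\varphi|^2)=\sum_{v\ \rm regular}|b(v)|^2n_v,\qquad I(\Gamma,B;|\varphi|^2)=\sum_{v/\Gamma}n_v .$$
A given $v$ is regular for at most $d^d$ frames. Hence, **if all $n_v\ge0$**,
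$$I(\Gamma_E,B^E;|b\varphi|^2)\le\beta^2N_E,\qquad \sum_{E/\Gamma}N_E\le d^d\,I(\Gamma,B;|\varphi|^2).\tag{3}$$

**Proof of Theorem B.** In the compact case, $\mathsf M$ is the sum to be bounded, $n_v\ge0$, and $I(\Gamma,B;|\varphi|^2)=1$. Write $b\varphi=\sum a_i\chi_i$, with distinct irreducible characters $\chi_i$ of $\Gamma_E$ and $a_i\in\mathbb Z$. Then
$$\sum|a_i|\le\sum a_i^2\le\beta^2N_E .$$
Since $w$ is central, $\nu_E(\chi_i(w\,\cdot))$ is zero or a root of unity times a twisted Frobenius–Schur indicator. Its absolute value is therefore at most $1$. Proposition 2 and (3) give $\mathsf M\le2^d\beta^2d^d$. ∎

From now on we are in the supercuspidal case. We write $\mathsf M(e)$ and $N_E(e)$ to show the level.

## 4. Resolutions over fixed-point sets

The next lemma extends results of [SS] and [MS1] to fixed-point sets, which need not be subcomplexes.

**Lemma 3.** *Let $Y=B^A$, and assume one of the following:*

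* *(i) $J_\sigma=U_\sigma$, and $X$ is a representation of $G$;*
* *(ii) $A=\langle u\rangle\subset\Gamma$, $J_\sigma=U_\sigma\cap G_u^\circ$, and $X$ is a representation of $G_u^\circ$.*

*Then the cellular chain complex of $Y$ with coefficients $X^{J_\sigma}$ is a resolution of $X_Y=\sum_\sigma X^{J_\sigma}$. In case (i) with $X=V$, we have $V=V_Y\oplus V_Y^\perp$ for a $G^1$-invariant inner product.*

*Proof.* The groups $J_\sigma$ satisfy (U1)–(U3) on $Y$. In case (ii), (U2) follows from (C1), applied to the set of factorizations of a given element of $U_xU_y$. Write $e_c$ or $e_y$ for the projector attached to a cell $c$ or a point $y$.

We use the barycentric subdivision. A chain of cells $c_0<\dots<c_k$ has coefficient space $e_{c_k}X$. Fix $o\in Y$. Order the cells by $d(o,\bar c)$, and in case of equality by increasing dimension. Add the cells one at a time.

Let $Q$ be the set of cells preceding $c$, and let $z$ be the point of $\bar c$ nearest to $o$. We compute the relative complex, which is spanned by the chains in $Q\cup\{c\}$ containing $c$.

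Suppose $z\notin c$. The faces of $c$ in $Q$ are the proper faces whose closure contains $z$. They have a least element, so the relative complex is acyclic.

Suppose $z\in c$. Then no face of $c$ lies in $Q$. The cofaces in $Q$ form the set
$$\Lambda=\{c'>c:\ d(o,\bar c')<d(o,z)\}.$$
By (U3), the projectors $e_{c'}$ for $c'\ge c$ commute. Decompose $e_cX$ into joint eigenspaces $X'$. For each of them put $\Lambda'=\{c'\in\Lambda:e_{c'}=1\text{ on }X'\}$. The corresponding summand of the relative complex is the augmented chain complex of the poset $\Lambda'$ with coefficients $X'$, shifted to begin in degree $0$.

If $\Lambda'$ is nonempty, it is contractible. Indeed, for small $\eta>0$ consider
$$D=\{y\in Y:\ d(y,z)<\eta,\ \ d(o,y)<d(o,z),\ \ X'\subset X^{J_y}\}.$$
This set is convex by (U2), and it meets exactly the cells of $\Lambda'$. Its intersection with the open star of $c'\in\Lambda'$ is star-shaped about any point of $D\cap c'$. By McCord's nerve theorem, $D$ is weakly equivalent to $\Lambda'$.

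So the relative homology lies in degree $0$ and equals $q_cX$, where
$$q_c=e_c\prod_{c'\in\Lambda}(1-e_{c'}).$$
By induction, all higher homology vanishes.

It remains to show that $H_0\to X$ is injective. For this it suffices that $q_c$ kills $e_{c''}X$ for every $c''\in Q$. Let $y$ be the point of $\bar c''$ nearest to $o$. Then $y\ne z$, $d(o,y)\le d(o,z)$ and $e_{c''}X\subset e_yX$. By the CAT(0) inequality, the segment $(z,y]$ begins in a cell $c'\in\Lambda$. By (U2) and (U1),
$$e_ze_y=e_ze_{c'}e_y=e_{c'}e_y .$$
Hence $q_ce_y=0$, as required.

Finally let $X=V$. The $q_c$ are then mutually orthogonal self-adjoint projectors whose images span $V_Y$. Matrix coefficients of $V$ have compact support on $G^1$, so each vector is killed by almost all $e_c$. Thus $\sum_cq_c$ is defined on $V$, and it is the orthogonal projector onto $V_Y$. ∎

**Corollary 4.** *For unramified $\chi$, we have $\dim\operatorname{Hom}_H(V,\chi)\le\sup_e\mathsf M(e)$.*

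*Proof.* Let $t\in\Omega$ and $Y=B^t$. The $G^1$-module $V$ is a direct summand of a finite sum of copies of $C_c^\infty(G^1)$. So it is projective over the closed subgroup $\Gamma_t$, and so is its summand $V_Y$.

Lemma 3 resolves $V_Y$ by modules compactly induced from the compact groups $\Gamma_{t,\sigma}$. Taking Euler characteristics gives
$$\dim\operatorname{Hom}_{\Gamma_t}(V_Y,\chi')=I(\Gamma_t,B^t;\varphi)$$
for every unramified character $\chi'$ of $\Gamma_t$. In particular, each term of $\mathsf M(e)$ is nonnegative. Now take $t=\theta$. Finitely many independent functionals on $V$ remain independent on $V_Y$ when $e$ is large. ∎

## 5. Descent preserves cuspidality

Until Corollary 8, $G$ is the group of points of any connected reductive $F$-subgroup of $\mathrm{GL}_d$. Distributions are functionals on the Hecke algebra of locally constant compactly supported measures. We identify measures with their densities, using Haar measures that give open pro-$p$ subgroups volume in $p^{\mathbb Z}$.

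Let $\mathcal D(G)$ be the space of invariant distributions supported on compact elements. Fix an isomorphism $\mathbb C\cong\bar{\mathbb Q}_2$. Call $\psi\in\mathcal D(G)$ *$2$-integral* if $\psi(ge_J)\in\bar{\mathbb Z}_2$ whenever a compact element $g$ normalizes an open pro-$p$ subgroup $J$. Such a $\psi$ is integral on all $\bar{\mathbb Z}_2$-valued densities.

**Lemma 5.** *Let $u\in G$ be a $2$-element with frame $E$, and put $L=G_u$. For $\psi\in\mathcal D(G)$ there is a unique distribution $\psi^E$ on $L$, supported on the regular elements, such that*
$$\psi^E(g\,e_{J\cap L})=\psi(g\,e_J)$$
*for all regular $g$ and all open pro-$p$ subgroups $J\subset G$ normalized by $g$. It is $L$-invariant, and it is $2$-integral if $\psi$ is.*

*Proof.* Let $J'\subset J$ be open and normalized by $g$ and $J$. The function $h\mapsto\psi(he_{J'})$ has mean $\psi(ge_J)$ on $gJ$. By (C2) it has the same mean on $g(J\cap L)$, because $J_{g_2}\subset L$.

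So the formula is compatible with refinement. It therefore defines a distribution on the regular elements in each compact open subgroup of $G$, and these distributions agree on overlaps. The remaining assertions follow from the formula. ∎

Define $\psi_u(f)=\psi^E\big(u\cdot(1_{\rm odd}f)\big)$. This is an invariant distribution on $G_u$, supported on odd elements. For odd $y\in G_u$ and $J$ normalized by $uy$, it satisfies
$$\psi_u(y\,e_{J_u})=\psi(uy\,e_J).\tag{4}$$

The next lemma is an analogue of Brauer's second main theorem. Its proof adapts the classical argument that counts cyclic words in the trace of a power. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_2$, with maximal ideal $\mathfrak m$.

**Lemma 6.** *Let $\psi\in\mathcal D(G)$ be $2$-integral. Let $i$ and $i'$ be $\mathcal O$-valued idempotents in the Hecke algebras of $G$ and of $L=G_u$. Suppose that $uiu^{-1}=i$, and that $i|_L\equiv i'\pmod{\mathfrak m}$ as functions. Then $\psi(ui)=\psi_u(i')$.*

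*Proof.* Let $D,R$ be powers of $2$ and $N=DR$. Take $R$ so large that it kills all $2$-elements. Define $\bar{\mathbb Z}_2$-valued measures on $G^N$ and $L^N$ by
$$\mu(f_1\otimes\dots\otimes f_N)=\psi\big(u\,(f_1i)*\dots*(f_Ni)\big),$$
$$\mu'(f_1\otimes\dots\otimes f_N)=\psi_u\big((f_1i')*\dots*(f_Ni')\big).$$
Regard $\mu'$ as a measure on $G^N$. The total masses are $\psi(ui)$ and $\psi_u(i')$. By the trace property, both measures are invariant under
$$\tau(g_1,\dots,g_N)=(u^{-1}g_Nu,\ g_1,\dots,g_{N-1}).$$
The order of $\tau$ is a power of $2$. The fixed points of $\tau^D$ are the $D$-periodic tuples in $L^N$.

Choose a compact open set $S\subset G$, stable under conjugation by $u$, containing the supports of $i$ and $i'$. Both measures are carried by the compact open $\tau$-stable set
$$\Sigma=\{(g_k)\in S^N:\ ug_1\cdots g_N\text{ is compact}\}.$$

Let $(g_k)\in\Sigma$ be fixed by $\tau^D$. Then $z=g_1\cdots g_D$ is compact, and $z^R$ is odd. Choose an open pro-$p$ subgroup $J_0$ normalized by $u$ and $z$, and put $J_k=g_k^{-1}J_{k-1}g_k$. Call $\mathcal B=\prod_kg_kJ_k$ a *box* if each $g_kJ_k$ lies in $S$, with $i$ constant on $g_kJ_k$ and $i'$ constant on $g_kJ_k\cap L$. This holds when $J_0$ is small. For a box,
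$$\mu(\mathcal B)=\alpha^R\,\psi(uz^Re_{J_0}),\qquad \mu'(\mathcal B)=\alpha'^R\,\psi_u(z^Re_{J_0\cap L}),$$
where
$$\alpha=\prod_{k=1}^Di(g_k)\operatorname{vol}(J_k),\qquad \alpha'=\prod_{k=1}^Di'(g_k)\operatorname{vol}(J_k\cap L).$$
Since $p$ is odd, $\alpha\equiv\alpha'\pmod{\mathfrak m}$. By (4), $|\mu(\mathcal B)-\mu'(\mathcal B)|_2\le\delta_R$, where $\delta_R$ depends only on $R$ and $\mathcal O$, and tends to $0$ as $R\to\infty$.

By (C1), a nonempty intersection of boxes contains a $\tau^D$-fixed point, and it is a box about that point. Cover the $\tau^D$-fixed points of $\Sigma$ by a finite $\tau$-stable family of boxes, with union $\Sigma_0$. Inclusion–exclusion and the ultrametric inequality give
$$|\mu(\Sigma_0)-\mu'(\Sigma_0)|_2\le\delta_R .$$

Partition $\Sigma\smallsetminus\Sigma_0$ into cosets of $J^N$, where $J$ is a small open pro-$p$ subgroup normalized by $u$. By (C1), a $\tau^D$-stable coset would contain a $\tau^D$-fixed point. So every $\tau$-orbit of these cosets has length divisible by $2D$. Therefore
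$$|\psi(ui)-\psi_u(i')|_2\le\max(\delta_R,|2D|_2).$$
Let $D,R\to\infty$. ∎

### Jacquet idempotents

Let $\lambda$ be an $F$-cocharacter of $\mathbf G$, let $\varpi$ be a uniformizer, and put $a=\lambda(\varpi)$. Let $P=MU$ be the parabolic subgroup for which $M$ is the centralizer of $\lambda$ and $a$ contracts $U$. Let $m\in M$ be compact.

Choose an $m$-stable lattice $\mathcal L\subset F^d$ graded by the weights of $\lambda$. For $n\ge1$ put
$$K=G\cap(1+\varpi^n\operatorname{End}\mathcal L),\qquad T=e_K\,a\,e_K .$$
The group $K$ is normalized by $m$ and has an Iwahori decomposition with respect to $P$.

We use the stability theorem of Dat, Helm, Kurinczuk and Moss in the following form. *The algebra $\mathbb Z_2[K\backslash G/K]$ contains an idempotent $\varepsilon_G$ commuting with $T$, such that $T(e_K-\varepsilon_G)$ is nilpotent and $T\varepsilon_G$ is invertible in the corner algebra of $\varepsilon_G$.*

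Here is the deduction from [DHKM, Theorem 1.2 and Corollary 1.5]. By those results, $\mathbb Z_2[G/K]$ and its Jacquet module are admissible over a noetherian quotient of the Bernstein centre. By Jacquet's lemma, the localization of $\mathbb Z_2[K\backslash G/K]$ at $T$ is therefore a finite module over that ring. Cayley–Hamilton for $T^{-1}$ and noetherianity give a relation $T^c(1-Tq(T))=0$, where $q$ has central coefficients and $c\geq1$. Take $\varepsilon_G=(Tq(T))^c$.

In any ring, an idempotent with these properties is unique and commutes with everything that commutes with $T$. For an admissible representation $\pi$ with character $\Theta_\pi$, Jacquet's lemma gives
$$\Theta_\pi(m\varepsilon_G)=\operatorname{tr}\big(m\mid(r_P\pi)^{K\cap M}\big).\tag{5}$$
Call $\psi\in\mathcal D(G)$ *cuspidal* if $\psi(m\varepsilon_G)=0$ for all such data with $\lambda$ noncentral.

Write $m=vy$ with $v=m_2$. The same $\lambda,\mathcal L,n$ define an idempotent $\varepsilon_{G_v^\circ}$.

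**Proposition 7.** *If $\psi\in\mathcal D(G)$ is $2$-integral, then $\psi(m\varepsilon_G)=\psi_v(y\,\varepsilon_{G_v^\circ})$.*

*Proof.* Restrict $v$-invariant $\mathcal O$-valued densities to $G_v$ and reduce modulo $\mathfrak m$. This is a ring homomorphism, the Brauer homomorphism (compare [TV]). Indeed, in a convolution the cosets not fixed by $v$ cancel in pairs, and all volumes of open pro-$p$ subgroups are $1$ modulo $\mathfrak m$.

By (C1), this homomorphism sends $y^je_K$ and $T$ to the reductions of their counterparts for $G_v^\circ$. By uniqueness, it sends $\varepsilon_G$ to the reduction of $\varepsilon_{G_v^\circ}$.

Choose an odd $l$ with $y^l\in K$, and let $\mathcal O$ contain the $l$-th roots of unity. For each such root $\zeta$, apply Lemma 6 to the idempotent
$$\frac1l\sum_{j=0}^{l-1}\zeta^{-j}y^j\varepsilon_G$$
and its counterpart for $G_v^\circ$. Multiply by $\zeta$ and sum over $\zeta$. ∎

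We return to the supercuspidal representation $V$. Let $\varphi$ also denote $\Theta_V\cdot1_{G^1}$, so that $\varphi(\sigma,g)=\varphi(ge_{U_\sigma})$. By Deligne's theorem [De], a supercuspidal character is supported on elements that are compact modulo the centre. Hence $\varphi\in\mathcal D(G)$. It is $2$-integral, because each $\varphi(ge_J)$ is a sum of roots of unity.

**Corollary 8.** *If $\lambda$ is not central in $G$, then $\varphi_v(y\,\varepsilon_{G_v^\circ})=0$. If $G_v^\circ$ has a larger split centre than $G$, then $\varphi_v=0$.*

*Proof.* Twisting by a character of $G/G^1$ multiplies $T$ by a scalar, so it fixes $\varepsilon_G$. Hence $\varepsilon_G$ is supported in $G^1$. By (5), $\varphi(m\varepsilon_G)=0$, and Proposition 7 gives the first claim.

For the second claim, take $\lambda$ central in $G_v^\circ$ but not in $G$. Then $\varepsilon_{G_v^\circ}=e_{K_v}$. As the remaining data vary, the measures $ye_{K_v}$ span the test functions on the odd elements. ∎

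## 6. Cuspidal integral distributions have short expansions

**Lemma 9.** *For irreducible representations $\pi,\pi'$ of a reductive group $G$ of rank at most $r$, the sum $\sum_i\dim\operatorname{Ext}^i_{G^1}(\pi,\pi')$ is bounded.*

*Proof.* Embed $\pi'$ in $i_P\rho$, where $\rho$ is an irreducible supercuspidal representation of the Levi subgroup $M$. The module $\rho$ is injective over $M^1$. Hence
$$\operatorname{Ext}^*_{G^1}(\pi,i_P\rho)=H^*\big((M\cap G^1)/M^1,\ \operatorname{Hom}_{M^1}(r_P\pi,\rho)\big).$$
The group here is a lattice of rank at most $r$, and the module has bounded dimension. So this cohomology has bounded dimension.

The quotient $i_P\rho/\pi'$ has bounded length. The long exact sequence now bounds $\dim\operatorname{Ext}^i_{G^1}(\pi,\pi')$ for all $\pi'$, by induction on $i$. These groups vanish for $i>r$, because $G^1$ acts properly on its building. ∎

Let $\mathcal R$ be the complexified Grothendieck group of representations of finite length. Let $\|\xi\|_1$ be the sum of the absolute values of the coefficients of $\xi$ in the basis of irreducibles. Put
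$$EP(\pi,\pi')=\sum_i(-1)^i\dim\operatorname{Ext}^i_{G^1}(\pi,\pi'),$$
and extend sesquilinearly. We use three known results, valid in every characteristic.

**(F1) Density** ([Ka], [HL]). A test function with zero trace in all irreducible representations is killed by all invariant distributions. Hence, on a given finite-dimensional space of test functions, any invariant distribution agrees with some $\Theta_\xi$, $\xi\in\mathcal R$.

**(F2) Elliptic theory.** The form $EP$ is Hermitian and positive semidefinite. Its radical is spanned by the properly induced representations and the differences $\pi-\pi\otimes\omega$ with $\omega$ unramified. The quotient is an orthogonal sum of spaces $\mathcal R_j$. Each $\mathcal R_j$ is spanned by at most $|W|$ irreducibles from one Bernstein block, and each block contributes finitely many nonzero $\mathcal R_j$.

This follows from the $R$-group formula [OS, Theorems 2–4], together with [Ar, Proposition 2.1] and the Langlands classification. Each $\mathcal R_j$ is spanned by the constituents of one representation induced from a discrete series. To pass to $G^1$, twist so that a cocompact lattice $\Lambda$ of the split centre acts trivially. Then $EP(\pi,\pi')=\sum_\omega EP_{G/\Lambda}(\pi,\pi'\otimes\omega)$, where $\omega$ runs over the characters of $G/G^1\Lambda$.

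**(F3)** ([BDK, §5.5]). There is an operator $\Pi=1+\sum_{P\ne G}c_P\,i_Pr_P$ on $\mathcal R$ that kills all properly induced representations. The sum is over standard parabolic subgroups, and the $c_P$ depend only on the relative root system. In particular, $\|\Pi\xi\|_1\ll\|\xi\|_1$.

Now let $u\in\Gamma$ be a $2$-element such that $G'=G_u^\circ$ has the same split centre as $G$. Then $\Gamma'=G'\cap\Gamma$ equals $G'^1$. We apply the above results to $G'$. Put $Y=B^u$ and $J_\sigma=U_\sigma\cap G'$. For invariant distributions on $G'$, put
$$\psi(\sigma,g)=\psi(ge_{J_\sigma}),\qquad \langle\psi,\psi'\rangle_e=I\big(\Gamma',Y;\ \psi(\sigma,g)\overline{\psi'(\sigma,g)}\big).$$
Call an irreducible representation of $G'$ *visible* at level $e$ if it has a nonzero $J_\sigma$-fixed vector for some $\sigma$ meeting $Y$.

**Lemma 10.** *Let $\pi,\pi'$ be irreducible representations of $G'$.*

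1. *If $\pi'$ is visible, then $\langle\Theta_\pi,\Theta_{\pi'}\rangle_e=EP(\pi,\pi')$. Otherwise this pairing is $0$.*
2. *The form $\langle\ ,\ \rangle_e$ is positive semidefinite on all invariant distributions.*
3. *If $C$ is a coset of $\Gamma'$ in $\tilde\Gamma_u\smallsetminus\Gamma_u$ with $C^2=\Gamma'$, then $|I_C(\Gamma',Y;\Theta_\pi(\sigma,x^2))|\ll1$.*

*Proof.* For a visible irreducible $X$ we have $X_Y=X$. So Lemma 3 gives a finite projective resolution of $X$ over $\Gamma'$. Taking Euler characteristics proves part 1.

The form $\langle\ ,\ \rangle_e$ involves only a finite-dimensional space of test functions. So part 2 follows from part 1, (F1) and (F2).

For part 3, we may assume that $\pi$ is visible. Let $X$ be its space, and write the module induced from $\Gamma'$ to $\Gamma'\cup C$ as $X\oplus X_1$. An element $x\in C$ acts on $X\otimes X_1$ by $v\otimes v_1\mapsto xv_1\otimes xv$. If $x$ stabilizes $\sigma$, its trace on $X^{J_\sigma}\otimes X_1^{J_\sigma}$ is $\Theta_\pi(\sigma,x^2)$.

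Hence the integral is the Lefschetz number of the involution that $C$ induces on the $\Gamma'$-coinvariants of the chain complex with coefficients $X^{J_\sigma}\otimes X_1^{J_\sigma}$. These coinvariants are unchanged if $X_1^{J_\sigma}$ is replaced by $X_1$. By Lemma 3, their homology is dual to $\operatorname{Ext}^*_{\Gamma'}(X,X_1^\vee)$. Since $X_1$ is a conjugate of $\pi$, Lemma 9 applies. ∎

**Proposition 11.** *Let $\psi\in\mathcal D(G')$ be cuspidal. Suppose that $\psi(\sigma,\cdot)$ is a virtual character of $\Gamma'_\sigma$ for all $\sigma$ and $e$, and that $N=\liminf_e\langle\psi,\psi\rangle_e$ is finite. Then, on compact elements, $\psi=\Theta_\xi$ for some $\xi\in\mathcal R$ with $\|\xi\|_1\ll N$.*

*Proof.* For $\zeta\in\mathcal R$, the functional $\langle\,\cdot\,,\Theta_\zeta\rangle_e$ is evaluation at a test function $f_{\zeta,e}$. For large $e$, Lemma 10 gives $\Theta_\pi(f_{\zeta,e})=EP(\pi,\zeta)$ for all $\pi$. By (F1), $\ell(\zeta)=\psi(f_{\zeta,e})$ is therefore independent of large $e$.

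The number $\ell(\pi)$ is an integer for irreducible $\pi$, being a signed sum of inner products of virtual characters. By Cauchy–Schwarz,
$$|\ell(\zeta)|^2\le N\cdot EP(\zeta,\zeta).$$
So $\ell$ factors through $\bigoplus\mathcal R_j$. Write $\ell=EP(\xi_j,\cdot)$ on $\mathcal R_j$, with $\xi_j\in\mathcal R_j$. Then $\sum_j\|\xi_j\|^2\le N$, where $\|\cdot\|$ is the $EP$-norm.

Choose a basis of $\mathcal R_j$ consisting of irreducibles. Its Gram matrix is integral and nonsingular. Its size is bounded by (F2), and its entries are bounded by Lemma 9. By Cramer's rule, $\|\xi_j\|_1\ll\|\xi_j\|$ in this basis.

If $\xi_j\ne0$, it pairs to a nonzero integer with some basis vector, so $\|\xi_j\|\gg1$. Hence only finitely many $\xi_j$ are nonzero, and $\|\xi_j\|_1\ll\|\xi_j\|^2$. Their sum gives $\xi_0\in\mathcal R$ with
$$\ell=EP(\xi_0,\cdot),\qquad\|\xi_0\|_1\ll N .$$

Put $\xi=\Pi\xi_0$, so that $\|\xi\|_1\ll N$. Let $f$ be supported on compact elements. Van Dijk's formula says $\Theta_{i_Pr_P\pi}(f)=\Theta_{r_P\pi}(f^{(P)})$, and the constant term $f^{(P)}$ is supported on compact elements of $M$. By (5), there is a linear combination $f'$ of elements $m\varepsilon_{G'}$, with $\lambda$ noncentral, such that
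$$\Theta_{\Pi\pi}(f)=\Theta_\pi(f+f')\quad\text{for all }\pi.$$

This functional of $\pi$ kills the radical of $EP$ and vanishes outside finitely many Bernstein blocks. By (F2), it equals $EP(\pi,\zeta)$ for some $\zeta$. Cuspidality and (F1) now give, for large $e$,
$$\psi(f)=\psi(f+f')=\psi(f_{\zeta,e})=EP(\xi_0,\zeta)=\Theta_\xi(f).\qquad∎$$

## 7. Proof of Theorem A

### 7.1. Supercuspidal representations

We first check that all $n_v$ are nonnegative. If $G_v^\circ$ has a larger split centre than $G$, then $n_v=0$ by (4) and Corollary 8. Otherwise, (1) and (4) give
$$n_v=[\Gamma_v:\Gamma\cap G_v^\circ]^{-1}\langle\varphi_v,\varphi_v\rangle_e\ge0,$$
by Lemma 10. So (3) holds. For large $e$, $I(\Gamma,B;|\varphi|^2)=EP(V,V)$ is bounded, by Lemmas 9 and 10. Putting $N_E^*=\liminf_eN_E(e)$, we obtain
$$\sum_{E/\Gamma}N_E^*\ll1.\tag{6}$$

Fix a term $(E,b,w)$ of Proposition 2, and put $G'=G_w^\circ$. A regular element $vy$ lies in $G_v^\circ\subset G'$. If $G'$ has a larger split centre than $G$, so does each such $G_v^\circ$. In that case $b\varphi=0$ by Corollary 8, and the term vanishes.

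Otherwise put $\psi=b\,\varphi^E\in\mathcal D(G')$. We verify the hypotheses of Proposition 11.

* *Integrality.* By Lemma 5, $\psi(\sigma,g)=b(g)\varphi(\sigma,g)$. This is a virtual character of $\Gamma'_\sigma$. Also $\psi$ is $2$-integral.
* *Cuspidality.* Take data $\lambda$ and $m=vy$ in $G'$, with $\lambda$ noncentral. If $v$ is not regular, then $\psi_v=0$. If $v$ is regular, its connected centralizer in $G'$ is $G_v^\circ$, and $\psi_v=b(v)\varphi_v$. In both cases, Proposition 7 for $G'$ and Corollary 8 give $\psi(m\varepsilon_{G'})=0$.
* *Norm.* By (1) and (3), $\langle\psi,\psi\rangle_e\le|W|\beta^2N_E(e)$.

Hence $\psi=\sum a_\pi\Theta_\pi$ on compact elements, with $\sum|a_\pi|\ll N_E^*$.

By (1), and because $b\varphi$ vanishes outside $\Gamma'$,
$$\nu_E\big((b\varphi)(\sigma,wg)\big)=\frac1{[\Gamma_E:\Gamma']}\sum_CI_C\big(\Gamma',Y;\psi(\sigma,wx^2)\big).$$
Here $C$ runs over the cosets in Lemma 10(3), and there are at most $[\Gamma_E:\Gamma']$ of them. The element $w$ is central in $G'$, so it acts on each $\pi$ by a root of unity. Lemma 10(3) therefore bounds this term by a constant times $N_E^*$.

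Proposition 2 and (6) now give $\mathsf M(e)\ll1$. By Corollary 4,
$$\dim\operatorname{Hom}_H(V,\chi)\ll1\quad\text{for $V$ supercuspidal and $\chi$ unramified.}\tag{7}$$

### 7.2. Orbits on flag varieties

Let $\Omega_G$ be the set of involutions in the coset $G\theta$. Let $P_0$ be a minimal parabolic subgroup of $G$.

**Lemma 12.** *The number of $P_0$-conjugacy classes in $\Omega_G$ is bounded.*

*Proof.* As in [Ha], we decompose along the Springer map; compare also [Da]. Fix a maximal split torus $S\subset P_0$. Let $M_0$ be its centralizer in $G$, and let $\tilde N$ be its normalizer in $G\rtimes\langle\theta\rangle$.

For each $t\in\Omega_G$, the group $P_0$ contains a $t$-stable maximal split torus [HW, §2]. So $t$ is $P_0$-conjugate into $\tilde N$. Its image in $\tilde N/M_0$, the Springer invariant, has boundedly many possible values.

Fix this value. The lattice $M_0/M_0^1$ has rank at most $r$. So the possible images of $t$ in $\tilde N/M_0^1$ form at most $|H^1(\mathbb Z/2,M_0/M_0^1)|\le2^r$ classes under $M_0$.

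Finally fix the image $tM_0^1$. The group $M_0^1\langle t\rangle$ is compact. Theorem B, applied to the trivial representation, bounds the number of $M_0^1$-classes of involutions in $tM_0^1$. ∎

### 7.3. General representations

This step is the usual geometric lemma; compare [Of]. Write $\pi$ as a quotient of $i_P\rho$, where $P=MU\supset P_0$, $M\supset M_0$, and $\rho$ is irreducible and supercuspidal.

The double cosets $P\backslash G/H$ correspond to the $P$-orbits in the conjugacy class of $\theta$. By Lemma 12 there are boundedly many, and each has a representative $t\in\tilde N$. Filtering $i_P\rho$ by orbits gives
$$\dim\operatorname{Hom}_H(\pi,\chi)\le\sum_t\dim\operatorname{Hom}_{P\cap G_t}(\rho,\chi_t).$$
Each $\chi_t$ is a conjugate of $\chi$ times a positive character, so it is unramified. Write $t(\cdot)$ for conjugation by $t$.

Suppose $M\cap t(U)=1$. Then $t(M)=M$, and the term is at most $\dim\operatorname{Hom}_{M_t}(\rho,\chi_t)$. This is bounded by (7), applied to $(M,t)$.

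Otherwise $M\cap t(U)$ is the unipotent radical of a proper parabolic subgroup of $M$. Let $n\in M\cap t(U)$. Then $t(n)\in U\cap t(M)$, and the commutator of $n$ and $t(n)$ lies in $U\cap t(U)$. So the coset $n\,t(n)\,(U\cap t(U))$ is $t$-stable.

The group $U\cap t(U)$ is an increasing union of $t$-stable pro-$p$ groups. By (C1), the coset therefore contains an element $h\in P\cap G_t$. This element is unipotent, so $\chi_t(h)=1$, and its image in $M$ is $n$. Thus every functional counted by this term is invariant under $M\cap t(U)$. It vanishes because $\rho$ is supercuspidal.

This proves the first inequality of Theorem A. For the second, the map $g\mapsto g\theta g^{-1}$ embeds $\mathbf X(F)$ in $\Omega_G$. By Lemma 12, $\mathbf X(F)$ is a union of boundedly many orbits $G/G_t$. Apply Frobenius reciprocity and the first inequality to each of them. ∎

## References

[AA1] A. Aizenbud, N. Avni, *Bounds on multiplicities of spherical spaces over finite fields*, J. Pure Appl. Algebra 223 (2019).

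[AA2] A. Aizenbud, N. Avni, *Bounds on multiplicities of symmetric pairs of finite groups*, arXiv:2202.12217.

[Ar] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).

[BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986).

[Da] S. Dagan, *Bound on multiplicities of symmetric pairs over p-adic fields*, arXiv:2508.19738.

[De] P. Deligne, *Le support du caractère d'une représentation supercuspidale*, C. R. Acad. Sci. Paris 283 (1976).

[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, J. Amer. Math. Soc. 37 (2024); arXiv:2203.04929.

[Dm] P. Delorme, *Constant term of smooth $H_\psi$-spherical functions on a reductive p-adic group*, Trans. Amer. Math. Soc. 362 (2010).

[Ha] T. Hayashi, *Uniform decomposition of the flag scheme by a symmetric subgroup action*, arXiv preprint, October 2024.

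[HL] G. Henniart, B. Lemaire, *Représentations des espaces tordus sur un groupe réductif connexe p-adique*, Astérisque 386 (2017).

[HW] A. Helminck, S. P. Wang, *On rationality properties of involutions of reductive groups*, Adv. Math. 99 (1993).

[Ka] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).

[MS1] R. Meyer, M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, J. Reine Angew. Math. 647 (2010).

[MS2] R. Meyer, M. Solleveld, *Characters and growth of admissible representations of reductive p-adic groups*, J. Inst. Math. Jussieu 11 (2012).

[Mu] J. Murray, *Strongly real 2-blocks and the Frobenius–Schur indicator*, Osaka J. Math. 43 (2006).

[Of] O. Offen, *On parabolic induction associated with a p-adic symmetric space*, J. Number Theory 170 (2017).

[OS] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013); arXiv:1105.3802.

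[PY] G. Prasad, J.-K. Yu, *On finite group actions on reductive groups and buildings*, Invent. Math. 147 (2002).

[Sh] S. Shechter, *Bounds on multiplicities of spherical spaces over finite fields – the general case*, arXiv preprint.

[SpSt] T. A. Springer, R. Steinberg, *Conjugacy classes*, in Lecture Notes in Math. 131 (1970).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).
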